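\documentclass[12pt]{amsart}

\usepackage{amssymb, hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\bF{{\mathbb F}}
\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bfHom{\mathbf{Hom}}
\newcommand\cH{{\mathcal H}}
\newcommand\cO{{\mathcal O}}
\newcommand\cR{{\mathcal R}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fg{\mathfrak{g}}
\newcommand\rD{{\rm D}}
\newcommand\gp{{\rm gp}}
\newcommand\id{{\rm id}}
\newcommand\red{{\rm red}}

\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Conf{Conf}
\DeclareMathOperator\Dist{Dist}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\GL{GL}
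\DeclareMathOperator\Gr{Gr}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Mat{Mat}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Spec{Spec}

\numberwithin{equation}{section}

\title[Factorization and universality]
{Homomorphisms of algebraic groups: factorization and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $G$ be a smooth connected affine algebraic group over an
algebraically closed field of characteristic $p > 0$, and let $H$ be
any algebraic group. We show that after an isogeny of bounded order,
every homomorphism $G \to H$ is a product of pairwise commuting
Frobenius twists of homomorphisms of bounded degree. This is a version
of Steinberg's tensor product theorem with no assumption of reductivity,
of complete reducibility, or on $p$. When $G$ is reductive and is not
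a torus, we also show that every quasi-projective scheme defined over
a finite field is an open subscheme of the moduli stack of actions
of $G$ on some projective space.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:int}

An action of an algebraic group $G$ on a proper variety $X$ is the
same thing as a homomorphism from $G$ to the locally algebraic group
$\Aut_X$. With the classification of actions in mind, Brion asked in
\cite{Brion} when the functor of homomorphisms $\bfHom_{\gp}(G,H)$ is
a scheme, and what its $H$-orbits look like. Extending results of
Grothendieck and Demazure \cite[Exp.~XI, XXIV]{SGA3}, he showed that
it is a smooth scheme with open orbits when $G$ is linearly reductive
and $H$ is smooth. Cotner then obtained representability whenever $G^0$
has no quotient isomorphic to $\bG_a$, and determined the closed orbits
when $G$ is affine and $H$ is reductive (see
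\cite[Thms.~1.1, 1.2]{Cotner}).

In characteristic $p > 0$, the only smooth connected affine groups that
are linearly reductive are the tori. For the other groups, conjugacy
classes of homomorphisms may move in families, and the Frobenius morphism
produces homomorphisms of arbitrarily large degree. Two questions arise:

\begin{itemize}
\item
Can all homomorphisms $G \to H$ be built from a bounded family by means
of the Frobenius morphism?

\item
Which schemes occur as moduli of conjugacy classes of homomorphisms?
\end{itemize}

Positive answers to the first question are known in three settings.
For irreducible representations of a simply connected semisimple group,
this is Steinberg's tensor product theorem \cite{Steinberg}. Liebeck and
Seitz \cite{LS} extended it to homomorphisms between simple groups in
good characteristic, provided that the image is completely reducible.
Secondly, every representation of $\bG_a$ is a commuting product of maps
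$t \mapsto \exp(t^{p^r} X_r)$; see the work of Suslin, Friedlander and
Bendel \cite[\S 1]{SFB}. Finally, Crumley obtained a similar
factorization for the $n$-dimensional representations of the group of
unitriangular $m \times m$ matrices when $p \geq \max(m,2n)$, and noted
that his formula fails for small $p$ (see \cite[\S 1]{Crumley}).

Our first main result answers the question in general, whether or not
$\bfHom_{\gp}(G,H)$ is representable. We work over an algebraically
closed field $k$ of characteristic $p > 0$. By a \emph{linear group} we
mean a smooth connected affine algebraic group. For a representation
$\rho$ of such a group, $\rho^{[r]}$ denotes the representation obtained
by raising all matrix entries to the power $p^r$. The \emph{degree} of
$\rho$ is the largest pole order of the entries of $\rho$ and $\rho^{-1}$
along the boundary of a fixed compactification. It is normalized so as
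to be invariant under pullback by isogenies; see the conventions below.

\begin{thm}\label{thm:fact}
Every linear group $G$ admits an isogeny $\tilde{G} \to G$ with the
following property. For any closed subgroup scheme $H \subset \GL_n$,
there is an integer $d$ such that every homomorphism $f : G \to H$
can be written as
\[ f = \rho_0 \, \rho_1^{[1]} \, \rho_2^{[2]} \cdots \rho_N^{[N]} \]
after pullback to a linear group $G'$, where:

\begin{enumerate}

\item[{\rm (i)}] $G' \to \tilde{G}$ is an \'etale isogeny of order at
most $d$.

\item[{\rm (ii)}] Each $\rho_r : G' \to \GL_n$ is a homomorphism of
degree at most $d$.

\item[{\rm (iii)}] The factors $\rho_r^{[r]}$ take values in $H$ and
commute pairwise. Fewer than $n^2$ of them have a non-commutative image.

\end{enumerate}

One may take $G' = \tilde{G}$ if $H = \GL_n$, or if $G$ is perfect,
or if $G$ is commutative.
\end{thm}

We may take $\tilde{G} = G$ when $G$ is a simply connected semisimple
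group, a torus or a vector group, but not in general (Example
\ref{ex:pgl}). For $G = H = \bG_m$, the theorem amounts to writing an
integer in base $p$. For $G = \bG_a$, it describes the one-parameter
subgroups of an arbitrary group $H$, with no need for an exponential map.
For $G$ perfect, it shows that a homomorphism is determined by a member
of a bounded family together with fewer than $n^2$ integers. The
affineness assumptions are harmless (Remark \ref{rem:nonaffine}), and
so the theorem applies to actions on any proper variety. In contrast with
Steinberg's theorem, the factors are not unique; also, our proof gives no
explicit value of $d$.

To prove Theorem \ref{thm:fact}, we consider the subalgebras of
$\Mat_n$ generated by the images of the Frobenius kernels of $G$. They
form a chain of bounded length, which must be constant on a long interval.
On such an interval, $f$ provides an approximate splitting of a central
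extension of $G$. The main point is to turn approximate splittings into
genuine ones (Proposition \ref{prop:key}). This yields the factor
$\rho_0$, and we then iterate.

We turn to the second question. The scheme $\bfHom_{\gp}(G,H)$ is known
to be singular in some cases, but little else is known about its geometry,
even for reductive $G$ and $H$ (see \cite[\S 1.1]{Cotner}). Our second
main result shows that for reductive groups, there is nothing between
rigidity and arbitrary behavior.

\begin{thm}\label{thm:univ}
Let $G$ be a connected reductive group which is not a torus. Let $Z$ be
the base change to $k$ of a quasi-projective scheme over a finite subfield.
Then for some $n$, the scheme $\bfHom_{\gp}(G,\GL_n)$ contains an open
subscheme which is stable under conjugation and is a $\PGL_n$-torsor
over $Z$. The same holds for the scheme $\bfHom_{\gp}(G,\PGL_n)$ of actions
of $G$ on $\bP^{n-1}$.
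\end{thm}

The schemes $\bfHom_{\gp}(G,\GL_n)$ are defined over $\bF_p$. So as $n$
varies, their singularities are, up to smooth factors, exactly those of the
schemes of finite type defined over $\bF_p$. In other words, they satisfy
the equicharacteristic form of Murphy's law \cite{Vakil}, already for
$G = \SL_2$. They also have components that are generically non-reduced,
and components that are not unirational. Theorem \ref{thm:univ} is proved
by realizing configurations of subspaces inside tensor products of
Frobenius twists. The use of configurations goes back to Mn\"ev
\cite{Mnev}; see \cite{Reineke, Schmiermann} for related constructions.

The paper is arranged as follows. Section \ref{sec:comm} deals with the
extension of homomorphisms from Frobenius kernels of commutative groups.
This is applied to central extensions in Section \ref{sec:central}, and
Theorem \ref{thm:fact} is proved in Section \ref{sec:prooffact}.
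Section \ref{sec:conf} constructs the configurations used in Section
\ref{sec:proofuniv} to prove Theorem \ref{thm:univ}. The last two sections
are independent of the previous ones.

\medskip

\noindent
{\bf Notation and conventions.}
Algebraic groups are group schemes of finite type over $k$. Kernels and
intersections are scheme-theoretic. An \emph{isogeny} is a surjective
homomorphism of linear groups with finite kernel, and its \emph{order} is
the order of that kernel. The derived subgroup of a linear group $G$ is
denoted by $\rD(G)$, and the $r$th Frobenius kernel by $G_r$. An \'etale
isogeny $G' \to G$ induces isomorphisms $G'_r \simeq G_r$, which we treat
as identifications. The algebra of distributions $\Dist(G_r)$ is the dual
of $\cO(G_r)$. The units of a finite-dimensional algebra $B$ form a linear
group $B^{\times}$.

The degree is defined as follows. Fix a normal projective variety
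$\bar{G}$ containing $G$ as a dense open subset. For an isogeny $G' \to G$
and $\varphi \in \cO(G')$, put
\[ \deg(\varphi) = \max_w \, \max(0, - w(\varphi)), \]
where $w$ runs over the valuations of $k(G')$ that extend the order of
vanishing along some prime divisor contained in $\bar{G} \setminus G$.
The functions of degree at most $d$ form a finite-dimensional subspace
$\cO(G')_{\leq d}$. For $\rho : G' \to \GL_n$, we let $\deg(\rho)$ be the
largest degree of an entry of $\rho$ or of $g \mapsto \rho(g)^{-1}$. Then
\begin{equation}\label{eqn:deg}
\deg(\rho \rho') \leq \deg(\rho) + \deg(\rho'), \quad
\deg(\rho^{[1]}) = p \deg(\rho).
\end{equation}

\section{Commutative groups}
\label{sec:comm}

We begin with a way to discard nilpotents in the target.

\begin{lemma}\label{lem:red}
For any affine algebraic group $E$, there is an integer $a$ such that
every homomorphism $G_{r+a} \to E$, where $G$ is a linear group and
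$r \geq 1$, sends $G_r$ to $E^0_{\red}$.
\end{lemma}

\begin{proof}
Choose $a$ such that $x^{p^a} = 0$ for all nilpotent $x \in \cO(E)$.
We have $\cO(G_{r+a}) \simeq k[t_1,\ldots,t_l]/(t_i^{p^{r+a}})_i$.
An element of this ring whose $p^a$th power vanishes lies in
$(t_i^{p^r})_i$, the ideal of $G_r$. So the connected scheme $G_r$ is
sent to $E_{\red}$, and hence to $E^0_{\red}$.
\end{proof}

Let $W_m$ be the group of Witt vectors of length $m$. We say that a linear
group is \emph{standard} if it is a product of copies of $\bG_m$ and of
Witt groups. We will use two facts from \cite[VII.9, VII.10]{Serre}.
Every commutative linear group is the target of an isogeny from a standard
group. Every commutative extension of $W_m$ by $\bG_a$ is the pushout of
$0 \to \bG_a \to W_{m+1} \to W_m \to 0$ by an endomorphism of $\bG_a$.

\begin{lemma}\label{lem:witt}
An exact sequence $0 \to U \to E \to W_m \to 0$ of commutative linear
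groups splits if $p^m E = 0$.
\end{lemma}

\begin{proof}
The group $U$ is unipotent. If $U = \bG_a$ and the sequence does not split,
then $E$ is isogenous to $W_{m+1}$, and so $p^m E \neq 0$. In general, we
choose a subgroup $\bG_a \subset U$. By induction on $\dim(U)$, the map
$E/\bG_a \to W_m$ has a section. We conclude by applying the previous case
to the preimage of this section in $E$.
\end{proof}

Every commutative affine algebraic group $E$ has a functorial Verschiebung
$V$, whose composites with the Frobenius morphism $F$ are the multiplication
by $p$ (see \cite[IV.3.4]{DG}). As $k$ is perfect, we may view $V^m$ as a
homomorphism from $E$ to a twist of $E$. Its kernel $E[V^m]$ is killed by
$p^m$. On Witt groups, $V$ is the shift.

\begin{lemma}\label{lem:approx}
Let $A$ be a standard group, $E$ a commutative affine algebraic group, and
$s : A_1 \to E$ a homomorphism that extends to a homomorphism $A_r \to E$
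for every $r$.

\begin{enumerate}

\item[{\rm (i)}] $s$ extends to a homomorphism $t : A \to E$.

\item[{\rm (ii)}] Let $q : E \to A$ be a faithfully flat homomorphism such
that $qs$ is the inclusion. Assume that $q$ splits, or that
$\ker(q) \simeq C^{\times}$ for a finite-dimensional commutative algebra
$C$. Then we may choose $t$ so that $qt = \id$.

\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may treat each factor of $A$ separately. If $A = \bG_m$, then by
Lemma \ref{lem:red}, $s$ takes values in $E^0_{\red}$ and hence in its
maximal torus. Every homomorphism from $\mu_p$ to a torus extends to $\bG_m$.

Let $A = W_m$. All the extensions of $s$ take values in $E[V^m]$, so $s$
takes values in $E[V^m]^0_{\red}$ by Lemma \ref{lem:red}. It thus suffices
to show that every homomorphism $s$ from $A_1$ to a commutative linear
group $E$ killed by $p^m$ extends to $A$. Choose a subgroup
$\bG_a \subset E$. By induction on $\dim(E)$, the composite
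$A_1 \to E/\bG_a$ extends to $A$. By Lemma \ref{lem:witt}, this extension
lifts to a homomorphism $t' : A \to E$. Now $s - t'$ is a homomorphism
$A_1 \to \bG_a$. Since $V = 0$ on $\bG_a$, it factors through
$A_1/V A_1 = \alpha_p$. So it is a scalar multiple of the first Witt
coordinate, and extends to $A$.

(ii) If $q$ splits, then $E = A \times \ker(q)$ and we apply (i) to the
second component of $s$. It remains to show that $q$ splits when
$\ker(q) = C^{\times}$. In this case $E$ is a linear group. Its maximal
torus maps onto that of $A$, and the kernel is the maximal torus of
$C^{\times}$. So $q$ splits over the maximal torus of $A$.

Consider a factor $W_m$ of $A$, and take $t$ as in (i). Then $qt$ is the
identity on $A_1$, and hence is an isogeny. So it maps the linear group
$A[V^m]$ onto itself. It follows that $E[V^m] \to A[V^m]$ is surjective;
its kernel is $C^{\times}[V^m]$. The Verschiebung of $C^{\times}$ is induced
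by the algebra homomorphism $C^{(p)} \to C$, $c \otimes 1 \mapsto c^p$,
because that map satisfies $VF = p$ and $F$ is faithfully flat. Thus
$C^{\times}[V^m] = 1 + \fa$ for a nilpotent ideal $\fa$ of $C$, and this
is a linear group. Lemma \ref{lem:witt}, applied to the preimage of $W_m$
in $E[V^m]$, shows that $q$ splits over $W_m$.
\end{proof}

\section{Central extensions}
\label{sec:central}

We say that a linear group $G$ is \emph{admissible} if it satisfies the
following conditions:

\begin{enumerate}

\item[(A1)] $G/\rD(G)$ is standard.

\item[(A2)] Every isogeny $G' \to G$ is injective on $\rD(G')(k)$.

\end{enumerate}

Standard groups and simply connected semisimple groups are admissible.
If $G$ is admissible, then so is $G_K$ for any algebraically closed
extension $K/k$. Indeed, an isogeny onto $G_K$, together with a non-trivial
product of commutators in its kernel, spreads out over a $k$-variety and
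specializes to such data over $k$.

The next lemma is a variant of Kamgarpour's finiteness theorem for the true
commutator \cite[Thm.~1.1]{Kamgarpour}. As in his proof, we use the fact
that commutators lift to central extensions.

\begin{lemma}\label{lem:adm}
For every linear group $G$, there is an isogeny $\tilde{G} \to G$ with
$\tilde{G}$ admissible.
\end{lemma}

\begin{proof}
Let $m = 2 \dim(G)$, and let $Y \subset G^{2m}$ be the closed subset defined
by $[x_1,y_1] \cdots [x_m,y_m] = 1$. Consider an isogeny $G' \to G$. The
kernel $\Gamma$ of $G'(k) \to G(k)$ is finite and central. Let $Y'$ be the
preimage of $Y$ in $(G')^{2m}$. Every element of $\rD(G')(k)$ is a product
of $m$ commutators. So the product of commutators is a surjective map
$Y'(k) \to \Gamma \cap \rD(G')(k)$, with closed fibers. As $\Gamma$ is
central, this map factors through $Y(k)$. As $Y' \to Y$ is finite, the
resulting map has closed fibers as well. Thus the order of
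$\Gamma \cap \rD(G')(k)$ is at most the number of connected components of $Y$.

Choose $G'$ for which this order is maximal. Since isogenies are surjective
on derived subgroups, (A2) holds for $G'$ and for the source of any isogeny
onto $G'$. Now choose an isogeny $A \to G'/\rD(G')$ with $A$ standard, and
put $\tilde{G} = G' \times_{G'/\rD(G')} A$. This is an extension of $A$ by
$\rD(G')$, and hence a linear group. Its derived subgroup is contained in
$\rD(G')$ and maps onto it. So $\tilde{G}/\rD(\tilde{G}) = A$.
\end{proof}

Let $G$ be admissible, and $A = G/\rD(G)$. Denote by $\Psi$ the set of
endomorphisms of $A$ that restrict to the identity on $A_1$; these are
\'etale isogenies. For $\psi \in \Psi$, put
\[ G_{\psi} = G \times_{A,\psi} A \subset G \times A. \]
This is an extension of $A$ by $\rD(G)$, and the projection
$G_{\psi} \to G$ is an \'etale isogeny with kernel $\ker(\psi)$.
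We may now state the key splitting result.

\begin{proposition}\label{prop:key}
Let $G$ be admissible, and let
\[ 1 \longrightarrow Z \longrightarrow E
\stackrel{q}{\longrightarrow} G \longrightarrow 1 \]
be a central extension of affine algebraic groups. Let $s : G_1 \to E$ be
a homomorphism. Assume that for every $R \geq 1$, it extends to a
homomorphism $s_R : G_R \to E$ such that $q s_R$ is the inclusion and
$s_R(G_R)$ is normal in $E$.

Then there exist $\psi \in \Psi$ and a homomorphism
$\sigma : G_{\psi} \to E$ that lifts the projection $G_{\psi} \to G$ and
extends $s$. We may take $\psi = \id$ if $q$ splits, or if
$Z \simeq C^{\times}$ for a finite-dimensional commutative algebra $C$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:red}, we may replace $E$ with $E^0_{\red}$, and $s_R$ with
the restriction of $s_{R+a}$. The image of this restriction is
$s_{R+a}(G_{R+a}) \cap E_R$, which is normal. Both special cases are
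preserved. So we assume that $E$ is a linear group. Put $N_R = s_R(G_R)$.

We claim that for each $r$,
\begin{equation}\label{eqn:derived}
\rD(E)_r \subset N_R \quad \text{for all } R \gg 0.
\end{equation}
Let $c : E^{2m} \to \rD(E)$ be the product of $m$ commutators, where $m$ is
so large that $c$ is surjective. Choose a $k$-point $y$ at which $c$ is flat,
and put $c'(x) = c(y)^{-1} c(yx)$. Since
$E_R \subset q^{-1}(G_R) = Z N_R$, the image of $E_R$ in $E/N_R$ is central.
Hence $c'$ sends $(E_R)^{2m}$ to $N_R \cap \rD(E)$. On the other hand, $c'$
is flat at the neutral element, and so it induces an injection of completed
local rings
\[ \widehat{\cO}_{\rD(E),e} \longrightarrow \widehat{\cO}_{E^{2m},e}. \]
Let $\fa_R$ be the preimage of the ideal of $(E_R)^{2m}$. These ideals
decrease and have zero intersection. By Chevalley's lemma (see
\cite[VIII, \S 5, Thm.~13]{ZS}), $\fa_R$ is contained in the ideal of
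$\rD(E)_r$ for $R \gg 0$. As $\fa_R$ contains the ideal of
$N_R \cap \rD(E)$, the claim follows.

By (\ref{eqn:derived}), $s_R q$ is the identity on $\rD(E)_r$ for
$R \gg 0$. So $q : \rD(E) \to \rD(G)$ is an \'etale isogeny, and $s_R$
sends $\rD(G)_r$ to $\rD(E)$. Put $\bar{E} = E/\rD(E)$, and let
$\bar{q} : \bar{E} \to A$ be induced by $q$. Since $G \to A$ is smooth,
we have $A_r = G_r/\rD(G)_r$. Thus $s$ induces a homomorphism
$\bar{s} : A_1 \to \bar{E}$ which extends to every $A_r$. By Lemma
\ref{lem:approx}(i), $\bar{s}$ extends to a homomorphism
$t : A \to \bar{E}$. Then $\psi = \bar{q} t$ lies in $\Psi$.

Consider the group $G' = E \times_{\bar{E},t} A$. It is an extension of $A$
by $\rD(E)$, and hence a linear group. The map
\[ (q,\id) : G' \longrightarrow G_{\psi} \]
is an \'etale isogeny with kernel $Z \cap \rD(E)$. The subgroup $\rD(G')$
of $\rD(E)$ maps onto $\rD(G)$, so it equals $\rD(E)$ for dimension reasons.
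Applying (A2) to $G' \to G$, we see that the \'etale group $Z \cap \rD(E)$
is trivial. Thus $G' \simeq G_{\psi}$, and we let $\sigma$ be the projection
to $E$. As $t$ extends $\bar{s}$, the map $g \mapsto (s(g), g \, \rD(G))$
is a homomorphism $G_1 \to G'$ that lifts the inclusion in $G$. So it is
the identification of $G_1$ with $G'_1$, and $\sigma$ extends $s$.

Finally, we have shown that $\ker(\bar{q}) \simeq Z$. Also, $\bar{q}$ splits
if $q$ does. In the two special cases, Lemma \ref{lem:approx}(ii) therefore
allows us to repeat the construction with $\bar{q} t = \id$.
\end{proof}

\section{Proof of Theorem \ref{thm:fact}}
\label{sec:prooffact}

By Lemma \ref{lem:adm}, we may assume that $G$ is admissible; we keep the
degree function defined by the original group. We fix $H \subset \GL_n$.

Let $H^{[-j]} \subset \GL_n$ be the subgroup scheme obtained by taking
$p^j$th roots of the coefficients of the equations of $H$. These groups
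lie in one family. Indeed, $H$ descends to a subgroup scheme of $\GL_n$ over
a finitely generated subring $k_0$ of $k$. By base change, we get a closed
subgroup scheme
\[ \cH \subset \GL_n \times S, \quad S = \Spec(k_0 \otimes_{\bF_p} k), \]
and each $H^{[-j]}$ is a fiber $\cH_x$ with $x \in S(k)$. If $H = \GL_n$,
we take $\cH = \GL_n \times S$.

A homomorphism $u : G_r \to \GL_n$ induces an algebra homomorphism
$\Dist(G_r) \to \Mat_n$, whose image we denote by $B(u)$. Then $u$ takes
values in $B(u)^{\times}$. We say that $u$ is \emph{stable} if the kernel
of this algebra homomorphism is stable under conjugation by $G$. In that
case, $G$ acts on the algebra $B(u)$; we denote this action by $\theta_u$.

We first derive a uniform statement from Proposition \ref{prop:key}. The
compactness argument is of the kind used for strong approximation theorems
in \cite{BDLD}.

\begin{lemma}\label{lem:uniform}
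For every $r \geq 1$, there are integers $R = R(r) > r$ and $d = d(r)$ with
the following property. Let $x \in S(k)$, and let $u : G_r \to \cH_x$ be a
homomorphism which satisfies

\begin{enumerate}
\item[$(Q_R)$] $u$ extends to a stable homomorphism $u_R : G_R \to \cH_x$
such that $B(u_R) = B(u)$.
\end{enumerate}

Then there exist $\psi \in \Psi$ and a homomorphism
$\rho : G_{\psi} \to \cH_x \cap B(u)^{\times}$ such that:

\begin{enumerate}

\item[{\rm (a)}] $\rho$ agrees with $u$ on $G_1$, and conjugation by $\rho$
induces the action $\theta_u$ on $B(u)$.

\item[{\rm (b)}] $\psi = \id$ if $B(u)$ is commutative or $H = \GL_n$.

\item[{\rm (c)}] The order of $\psi$ and the degree of $\rho$ are at most $d$.

\end{enumerate}
\end{lemma}

\begin{proof}
Let $K/k$ be an algebraically closed extension, and let $(x,u)$ be a pair
over $K$ which satisfies $(Q_R)$ for \emph{all} $R > r$. We first show that
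there are $\psi$ and $\rho$ over $K$ which satisfy (a) and (b). Recall that
$G_K$ is admissible; we omit $K$ from the notation.

Put $B = B(u)$ and $L = \cH_x \cap B^{\times}$. Let $C$ be the center of $B$,
and $Z = L \cap C^{\times}$. Conjugation identifies $L/Z$ with a closed
subgroup scheme of $\GL(B)$. The homomorphism $u$ is stable, and
$\theta_u = \theta_{u_R}$ for all $R$. So the restriction of
$\theta_u : G \to \GL(B)$ to $G_R$ is the conjugation by $u_R$. As the $G_R$
are schematically dense in $G$, it follows that $\theta_u$ takes values in
$L/Z$. We may thus form the central extension
\[ E = G \times_{L/Z} L \]
of $G$ by $Z$. Define $s_R : G_R \to E$ by $s_R(h) = (h,u_R(h))$. For any
point $(g,l)$ of $E$, we have
\[ l \, u_R(h) \, l^{-1} = \theta_u(g)(u_R(h)) = u_R(g h g^{-1}), \]
and so $s_R(G_R)$ is normal in $E$. If $B$ is commutative, then
$E = G \times L$. If $H = \GL_n$, then $Z = C^{\times}$. Proposition
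\ref{prop:key} yields $\psi$ and $\sigma : G_{\psi} \to E$, and we take for
$\rho$ the second component of $\sigma$.

We now obtain the bounds. The pairs $(x,u)$ over $K$ are the $K$-points of
a $k$-scheme $X$ of finite type, a closed subscheme of the product of $S$
with the affine space $\Mat_n(\cO(G_r))$. Fix closed embeddings of $G$ and
$A$ in affine spaces. Say that $(x,u)$ satisfies $(P_d)$ if $u$ is stable
and there are $\psi$, $\rho$ over $K$ which satisfy (a), (b) and the
following conditions:
\begin{itemize}
\item $\psi$ and $\rho$ are given by polynomials of degree at most $d$ in
the coordinates of $A$ and $G \times A$;
\item $\ker(\psi)$ has at most $d$ points;
\item each entry of $\rho$ and $\rho^{-1}$ is a root of a monic polynomial
of degree at most $d$ with coefficients in $\cO(G)_{\leq d} \otimes K$.
\end{itemize}
For $K = k$, these conditions imply (c).

Each of $(P_d)$ and $(Q_R)$ asks for finitely many coefficients in $K$,
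subject to polynomial equations, rank conditions and conditions on the
$K$-points of $G$ and $A$. (Here we use that $G$ and $G_{\psi}$ are reduced,
and that $G_1$ is embedded in $G_{\psi} \subset G \times A$ independently of
$\psi$.) So each is expressed by a first-order formula with parameters in $k$.
By Chevalley's theorem, they define constructible subsets $P_d$ and $Q_R$
of the topological space of $X$. The $P_d$ increase, the $Q_R$ decrease,
and the first part of the proof shows that
\[ \bigcap_R Q_R \subset \bigcup_d P_d. \]
Since $X$ is quasi-compact for the constructible topology, we get
$Q_R \subset P_d$ for some $R$ and $d$.
\end{proof}

Next, we split off one factor. For a representation $f : G' \to \GL_n$ of
a linear group, we denote by $\langle f \rangle$ the subalgebra of $\Mat_n$
spanned by $f(G'(k))$.

\begin{lemma}\label{lem:step}
There is an integer $d_0$ with the following property. Let $x \in S(k)$,
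let $G' \to G$ be an \'etale isogeny, and let $f : G' \to \cH_x$ be a
homomorphism. Then there exist an \'etale isogeny $G'' \to G'$ of order at
most $d_0$ and two commuting homomorphisms
\[ \rho, f' : G'' \longrightarrow \cH_x \cap \langle f \rangle^{\times} \]
such that $f = \rho f'$ on $G''$, $\deg(\rho) \leq d_0$, and $f'$ is trivial
on $G_1$. Moreover, $G'' = G'$ if $\rho$ has a commutative image, or if
$H = \GL_n$, or if $G$ is perfect.
\end{lemma}

\begin{proof}
Put $r_0 = 1$ and $r_{j+1} = R(r_j)$, and let $d_0$ be the largest of the
$d(r_j)$ for $0 \leq j < n^2$. The restriction $u_j$ of $f$ to $G_{r_j}$ is
stable, since $f$ is a homomorphism and $G'(k) \to G(k)$ is surjective.
The algebras $B(u_0) \subset \cdots \subset B(u_{n^2})$ are contained in
$\langle f \rangle$, and their dimensions lie between $1$ and $n^2$. So
$B(u_j) = B(u_{j+1})$ for some $j < n^2$. Put $u = u_j$ and $B = B(u)$.
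Lemma \ref{lem:uniform} applies to $u$, and yields $\psi$ and $\rho$. We pull
back $f$ and $\rho$ to $G'' = (G' \times_G G_{\psi})^0$.

Conjugation by $f$ and conjugation by $\rho$ both induce $\theta_u$ on $B$.
Thus, $f' = \rho^{-1} f$ centralizes $B$. As $\rho$ takes values in $B$,
it commutes with $f'$, and so $f'$ is a homomorphism. It is trivial on
$G_1$ by (a).

If $H = \GL_n$, then $\psi = \id$ by (b). If $G$ is perfect, then $A$ is
trivial and again $\psi = \id$. Finally, the restriction of $f'$ to $G_{r_j}$
takes values in $B$, and hence in the center of $B$. Since $u = \rho f'$ on
$G_{r_j}$, the algebra $B$ is generated by $\langle \rho \rangle$ and its
center. So if $\rho$ has a commutative image, then $B$ is commutative and
$\psi = \id$.
\end{proof}

\medskip \noindent
{\bf Completion of the proof of Theorem \ref{thm:fact}.}
For a linear group $G'$, we have $\cO(G'/G'_1) = \cO(G')^p$. So a
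homomorphism $G' \to H^{[-j]}$ that is trivial on $G'_1$ has the form
$\tau^{[1]}$ for a homomorphism $\tau : G' \to H^{[-j-1]}$.

Put $f_0 = f$. Applying Lemma \ref{lem:step} repeatedly, we obtain a tower
of \'etale isogenies over $G$, and on it homomorphisms $f_j$, $\rho_j$ to
$H^{[-j]}$ such that
\[ f_j = \rho_j \, f_{j+1}^{[1]}, \quad \deg(\rho_j) \leq d_0. \]
Here the two factors commute and take values in $\langle f_j \rangle$.
By (\ref{eqn:deg}), we have $p \deg(f_{j+1}) \leq \deg(f_j) + d_0$. Hence
$\deg(f_j) \leq p^{-j} \deg(f) + d_0$. We stop at an integer $N$ such that
$\deg(f_N) \leq d_0 + 1$, and put $\rho_N = f_N$. Then
\[ f = \rho_0 \, \rho_1^{[1]} \cdots \rho_N^{[N]}, \]
and all factors take values in $H$. Raising entries to the power $p$ is a
ring automorphism of $\Mat_n(k)$. So for $i > j$, the factor $\rho_i^{[i]}$
takes values in $\langle f_{j+1}^{[j+1]} \rangle$, and therefore commutes
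with $\rho_j^{[j]}$.

List the factors having a non-commutative image. Each of them centralizes
the previous ones, but not itself. So the centralizer in $\Mat_n$ of the
first $i$ of them decreases strictly with $i$, and there are fewer than
$n^2$ such factors. Only these factors require an isogeny. Thus the total
isogeny has order at most $d_0^{n^2}$. It is trivial if $H = \GL_n$, or if
$G$ is perfect or commutative. (The last two properties are invariant under
isogeny.) We may take $d = d_0^{n^2} + 1$. \qed

\begin{example}\label{ex:pgl}
The isogeny $\tilde{G} \to G$ cannot be omitted. Let $p$ be odd, and let
$\tau$ be the natural representation of $\SL_2$. For $r \geq 1$, the product
$f = \tau \otimes \tau^{[r]}$ is an irreducible representation of $\PGL_2$
of dimension $4$. The non-trivial irreducible representations of $\PGL_2$
have dimension at least $3$. So in any commuting factorization of $f$ over
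$\PGL_2$, only one factor is non-trivial. It must be $\rho_0$, as $f$ is
non-trivial on the Frobenius kernel. But $\deg(f)$ is unbounded as $r$ grows.
\end{example}

\begin{remark}\label{rem:nonaffine}
A locally algebraic group $H$, for example $\Aut_X$ with $X$ proper, has a
largest linear subgroup. Every homomorphism from a linear group to $H$
factors through this subgroup, and so Theorem \ref{thm:fact} applies. Also,
any smooth connected algebraic group is generated by its largest linear
subgroup and a central anti-affine subgroup. The homomorphisms from the
latter to $H$ form a free abelian group of finite rank (see
\cite[Prop.~5.3]{Brion}).
\end{remark}

\section{Configurations of subspaces}
\label{sec:conf}

Consider a finite-dimensional vector space $V$, integers $d_1,\ldots,d_s$,
and a set of pairs $(i,j)$ with $i \neq j$ and $d_j \leq d_i$. The associated
\emph{configuration scheme} is the closed subscheme
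\[ \Conf \subset \Gr(d_1,V) \times \cdots \times \Gr(d_s,V) \]
that parametrizes the families of subbundles $(V_1,\ldots,V_s)$ such that
$V_j \subset V_i$ for all the given pairs. The group $\PGL(V)$ acts on it.
We need a global form of Mn\"ev's universality theorem. As in \cite{Reineke},
we encode quadratic equations as linear conditions on tensors of rank one.

\begin{proposition}\label{prop:conf}
Let $Z$ be as in Theorem \ref{thm:univ}. Then some configuration scheme has
a $\PGL(V)$-stable open subscheme which is equivariantly isomorphic to
$\PGL(V) \times Z$.
\end{proposition}

\begin{proof}
A projective scheme $Y$ over $\bF_q$ is projective over $\bF_p$, and
$Y \otimes_{\bF_q} k$ is open in $Y \otimes_{\bF_p} k$. So we may assume
that $Z$ is projective and defined over $\bF_p$. After a Veronese embedding,
$Z$ is a subscheme of the space of lines in $W = k^N$, where $N \geq 2$,
cut out by quadrics $\sum_{i \leq j} c_{ij} x_i x_j$ with coefficients in
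$\bF_p$. Put $V = W \otimes W$. Let $Q \subset V$ be the subspace of symmetric
tensors $(z_{ij})$ such that $\sum_{i \leq j} c_{ij} z_{ij} = 0$ for each of
these quadrics. Let $w_1,\ldots,w_N$ be the standard basis of $W$, and
$w_0 = w_1 + \cdots + w_N$. Our configuration consists of:

\begin{itemize}

\item a subspace $V_U$ of dimension $\dim(U)$ for every subspace
$U \subset V$ defined over $\bF_p$, with $V_U \subset V_{U'}$ whenever
$U \subset U'$;

\item lines $a_i \subset V_{W \otimes w_i}$ and
$b_i \subset V_{w_i \otimes W}$, for $0 \leq i \leq N$;

\item two subspaces $X$, $Y$ of dimension $N$, where $X$ contains all the
$a_i$ and $Y$ contains all the $b_i$;

\item a line $z$ contained in $X$, $Y$ and $V_Q$.

\end{itemize}

The standard projective frame of $V$ consists of the coordinate lines and
the line spanned by the sum of the basis vectors. Consider the open subscheme
of $\Conf$ on which the corresponding lines $V_U$ form a projective frame.
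The frames form a torsor under $\PGL(V)$. So this open subscheme is
$\PGL(V) \times \Phi$, where $\Phi \subset \Conf$ is defined by $V_U = U$ for
all $U$ in the standard frame. We show that $\Phi \simeq Z$.

Take a point of $\Phi$ with values in a $k$-algebra $A$. The set of those $U$
for which $V_U = U \otimes A$ is closed under sums and intersections, since
an inclusion between subbundles of equal rank is an equality. As
$\dim(V) \geq 3$, the standard frame generates the whole lattice of subspaces
defined over the prime field, by von Staudt's classical construction. Thus
$V_U = U \otimes A$ for all $U$.

It follows that $a_i = \ell_i \otimes w_i$ for line subbundles $\ell_i$ of
$W \otimes A$, and that $X = a_1 \oplus \cdots \oplus a_N$. The condition
$a_0 \subset X$ means that all the $\ell_i$ are equal to one line subbundle
$\ell$. So $X = \ell \otimes W$. Likewise, $Y = W \otimes \ell'$ and
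$b_i = w_i \otimes \ell'$. Then $z = X \cap Y = \ell \otimes \ell'$. This
line consists of symmetric tensors if and only if $\ell = \ell'$. In that
case, it lies in $Q \otimes A$ if and only if $\ell \in Z(A)$. Conversely,
every $\ell \in Z(A)$ gives a point of $\Phi$ by these formulas.
\end{proof}

\section{Proof of Theorem \ref{thm:univ}}
\label{sec:proofuniv}

For $G$ reductive, the functors $\bfHom_{\gp}(G,\GL_n)$ and
$\bfHom_{\gp}(G,\PGL_n)$ are schemes locally of finite type (see
\cite[Exp.~XXIV, Cor.~7.2.3]{SGA3}). Until the completion of the proof,
$G$ denotes a non-trivial semisimple group of adjoint type, and all modules
are finite-dimensional. We write $P^{[r]}$ for the $r$th Frobenius twist of
a $G$-module $P$. Then $H^1(G/G_r,P^{[r]})$ is semilinearly isomorphic to
$H^1(G,P)$. We will use the isomorphism
\begin{equation}\label{eqn:lim}
H^1(G,P) \simeq \varprojlim_r H^1(G_r,P),
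\end{equation}
due to Cline, Parshall and Scott (see \cite{CPS} and
\cite[II.4.12]{Jantzen}).

\begin{lemma}\label{lem:vanish}
Let $P$ be a $G$-module such that $H^1(G,P) = 0$.

\begin{enumerate}

\item[{\rm (i)}] $H^1(G,P^{[r]}) = 0$ for all $r \geq 0$.

\item[{\rm (ii)}] If $R$ is large enough, then
$H^1(G, P \otimes Q^{[R]}) = 0$ for every $G$-module $Q$ such that
$H^1(G,Q) = 0$.

\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $T$ be a maximal torus. The space
$H^1(G_1,k) = \Hom_{\gp}(G_1,\bG_a)$ embeds $T$-equivariantly in the dual of
$\Lie(G)/\Lie(T)$, so its weights are roots. They are divisible by $p$ in the
character group, since $T_1$ acts trivially. But $G$ is adjoint, so no root
is divisible by $p$. Thus $H^1(G_1,k) = 0$. The inflation-restriction sequence
now gives the assertion for $r = 1$, and hence for all $r$.

(ii) Choose $r$ such that $P^{G_r} = P^G$. The spaces $H^1(G_R,P)$ are
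finite-dimensional, and their inverse limit is zero by (\ref{eqn:lim}). So
the restriction $H^1(G_R,P) \to H^1(G_r,P)$ vanishes for all large $R$.
As $G_R$ acts trivially on $Q^{[R]}$, the restriction from
$H^1(G,P \otimes Q^{[R]})$ to $H^1(G_r,P \otimes Q^{[R]})$ vanishes as well.
Therefore
\[ H^1(G,P \otimes Q^{[R]}) \simeq P^G \otimes H^1(G/G_r,Q^{[R]}). \]
This is zero, since $H^1(G,Q^{[R-r]}) = 0$ by (i).
\end{proof}

\begin{lemma}\label{lem:ext}
There is a non-split exact sequence of $G$-modules
$0 \to L \to E \to L' \to 0$, where $L$ and $L'$ are simple and not
isomorphic, such that $\Ext^1_G(L,E) = \Ext^1_G(L',E) = 0$.
\end{lemma}

\begin{proof}
We work with the simply connected cover of $G$. All weights of $E$ will lie
in the root lattice, so that $E$ will be a $G$-module. Let $\fg$ be the Lie
algebra of this cover, and $B$ the positive Borel subgroup, with Lie algebra
$\fb$. Denote by $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$ the simple,
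Weyl and induced modules of highest weight $\lambda$. Recall from
\cite[II.2.12--II.2.14]{Jantzen} that simple modules have no
self-extensions, that $\Ext^1$ between simple modules is symmetric, and that
\begin{equation}\label{eqn:rad}
\Ext^1(L(\lambda),L(\mu)) \simeq \Hom({\rm rad}\, \Delta(\lambda), L(\mu))
\quad \text{for } \mu < \lambda.
\end{equation}
Let $\nu = (p-1)\varrho$, where $\varrho$ is the half-sum of the positive
roots. Then $\Delta(\nu) = L(\nu)$ is the Steinberg module (see
\cite[II.3.18]{Jantzen}). Put $\lambda = p \nu$. This weight lies in the root
lattice, as $p(p-1)$ is even.

Let $v \in \Delta(\lambda)$ be a highest weight vector, and $N$ the submodule
generated by $\fg v$. Since $\fg$ acts trivially on
$L(\lambda) = L(\nu)^{[1]}$, the submodule $N$ is contained in the radical.
The first Frobenius kernel fixes the image of $v$ in $\Delta(\lambda)/N$;
being normal, it acts trivially on this module. So $\Delta(\lambda)/N$ is the
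Frobenius twist of a quotient of $\Delta(\nu)$, and hence is simple. Thus
$N = {\rm rad}\, \Delta(\lambda)$. Also, $N \neq 0$ by Weyl's dimension formula.

Let $L(\mu)$ be a simple quotient of $N$. A non-zero homomorphism
$N \to L(\mu)$ is non-zero on the $B$-submodule $\fg v$. So the image of
$\fg v$ contains the highest weight line, the unique $B$-stable line of
$L(\mu)$. Such a homomorphism is therefore determined by its restriction to
the weight space $(\fg v)_{\mu}$. This space has dimension at most $1$,
because $\fb v = 0$. Put $L = L(\lambda)$ and $L' = L(\mu)$. By
(\ref{eqn:rad}), we get $\dim \Ext^1(L',L) = 1$. Let $E$ be the non-split
extension. In the exact sequence
\[ \Hom(L',L') \to \Ext^1(L',L) \to \Ext^1(L',E) \to \Ext^1(L',L') = 0, \]
the first map is bijective. Hence $\Ext^1(L',E) = 0$.

Finally, consider an extension $0 \to E \to X \to L \to 0$. All weights of
$X$ are at most $\lambda$, and so
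$\Hom(X,\nabla(\lambda)) \simeq (X_{\lambda})^*$. Choose a homomorphism
$X \to \nabla(\lambda)$ that is non-zero on $E_{\lambda}$. It is injective on
the socle $L$ of $E$, and hence on $E$. Its kernel is non-zero, because
$\dim(X_{\lambda}) = 2$. This kernel splits the extension.
\end{proof}

\begin{proposition}\label{prop:open}
Let $\Conf$ be a configuration scheme. Assume that some $\PGL(V)$-stable open
subscheme of $\Conf$ is a $\PGL(V)$-torsor over a scheme $Z$. Then for some
$n$, the scheme $M = \bfHom_{\gp}(G,\GL_n)$ has a $\PGL_n$-stable open
subscheme which is a $\PGL_n$-torsor over $Z$.
\end{proposition}

\begin{proof}
Take $E$ as in Lemma \ref{lem:ext}, and let $\Sigma \subset \End(E)$ be the
span of the image of $G(k)$. This algebra maps onto $\End(L) \times \End(L')$.
The kernel is non-zero as $E$ is not semisimple, and it is a sub-bimodule of
the simple bimodule $\Hom_k(L',L)$. So $\Sigma$ is the full stabilizer of $L$.
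It is Morita equivalent to the algebra of triangular $2 \times 2$ matrices.

Choose $R$ so large that $\Dist(G_R)$ maps onto $\Sigma$, and that Lemma
\ref{lem:vanish}(ii) holds for $P = \Hom_k(L,E)$ and $P = \Hom_k(L',E)$.
With $s$ the number of subspaces in the configuration, put
\[ I = E \otimes E^{[R]} \otimes \cdots \otimes E^{[(s-1)R]}. \]
Let $\Lambda \subset \End(I)$ be the span of the image of $G(k)$. It contains
the image of $\Dist(G_R)$, which is $\Sigma \otimes 1$. By induction on $s$,
it follows that
\[ \Lambda = \Sigma \otimes \Sigma^{[R]} \otimes \cdots
\otimes \Sigma^{[(s-1)R]}. \]
The simple $\Lambda$-modules $L_J$ are indexed by the subsets $J$ of
$\{1,\ldots,s\}$: we replace the $i$th copy of $E$ in $I$ with $L'$ if
$i \in J$, and with $L$ otherwise. They are pairwise non-isomorphic simple
$G$-modules, and $L_{\emptyset} \subset I$. By Lemma \ref{lem:vanish}(ii) and
induction on $s$, we have
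\begin{equation}\label{eqn:inj}
\Ext^1_G(L_J,I) = 0 \quad \text{for all } J.
\end{equation}

By Morita equivalence, a family of $\Lambda$-modules over a base scheme is the
same thing as a commutative cube of vector bundles. By this we mean bundles
$V_J$ with compatible maps $V_{J'} \to V_J$ for $J \subset J'$. The module
attached to a cube is $\bigoplus_J V_J \otimes L_J$. We fix the ranks $d_J$ as
follows. Put $d_{\emptyset} = \dim(V)$ and $d_{\{i\}} = d_i$. Put
$d_{\{i,j\}} = d_j$ if the inclusion $V_j \subset V_i$ is imposed in $\Conf$.
Put $d_J = 0$ in all other cases. Let $n = \sum_J d_J \dim(L_J)$.

The representations whose entries lie in the subcoalgebra
$\Lambda^* \subset \cO(G)$ form a closed subscheme $M_{\Lambda}$ of $M$,
namely the scheme of $\Lambda$-module structures on $k^n$. Let
$\Omega \subset M_{\Lambda}$ be the open subscheme on which each $V_J$ has rank
$d_J$ and each map $V_J \to V_{\emptyset}$ is injective on fibers.

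We claim that $\Omega$ is open in $M$. As it is locally closed, it suffices to
check that $\Omega$ contains all infinitesimal neighborhoods in $M$ of its
closed points. So let $A$ be a finite-dimensional local $k$-algebra, and let
$N = A^n$ be a representation over $A$ whose closed fiber $N_0$ lies in
$\Omega(k)$. The injectivity condition gives $\Hom_G(L_J,N_0) = 0$ for
$J \neq \emptyset$. As a $G$-module over $k$, $N$ is an iterated extension of
copies of $N_0$. So its composition factors are among the $L_J$, and its socle
is $L_{\emptyset}^{\oplus a}$ for some $a$. By (\ref{eqn:inj}), the inclusion
of this socle in $I^{\oplus a}$ extends to a homomorphism
$N \to I^{\oplus a}$, which must be injective. Hence the entries of $N$ lie in
$\Lambda^* \otimes A$. Thus $N$ is an $A$-point of $M_{\Lambda}$, and
therefore of $\Omega$. This proves the claim.

Now fix vector spaces $V_J$ of dimensions $d_J$, with $V_{\emptyset} = V$.
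Let $\cR$ be the scheme of commutative cubes of injective maps between them,
and put $\Gamma = (\prod_J \GL(V_J))/\bG_m$. The Morita equivalence yields
\[ \Omega \simeq \PGL_n \times^{\Gamma} \cR. \]
Taking images in $V$ identifies the quotient of $\cR$ by the free action of
$\prod_{J \neq \emptyset} \GL(V_J)$ with the scheme of decreasing families of
subbundles $V_J \subset V$ of ranks $d_J$. For an imposed pair $(i,j)$, such a
family has $V_{\{j\}} = V_{\{i,j\}} \subset V_{\{i\}}$, and there are no other
conditions. So this scheme is $\Conf$, and $\cR \to \Conf$ is a torsor under
the kernel of $\Gamma \to \PGL(V)$. The preimage $\cR'$ of the given open
subscheme is thus a $\Gamma$-torsor over $Z$. Then
$\PGL_n \times^{\Gamma} \cR'$ is the desired open subscheme of $M$.
\end{proof}

\medskip \noindent
{\bf Completion of the proof of Theorem \ref{thm:univ}.}
Let $G$ be as in the theorem. Its center $C$ is diagonalizable, so the weights
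of $C$ in a family of representations are locally constant. Hence
$\bfHom_{\gp}(G/C,\GL_n)$ is open in $\bfHom_{\gp}(G,\GL_n)$. Propositions
\ref{prop:conf} and \ref{prop:open}, applied to $G/C$, yield an open subscheme
$U$ as in the first assertion.

The morphism $\bfHom_{\gp}(G,\GL_n) \to \bfHom_{\gp}(G,\PGL_n)$ is \'etale.
Indeed, the obstructions to the existence and uniqueness of infinitesimal
lifts lie in $H^2(G,k)$ and $H^1(G,k)$, and both groups vanish (see
\cite[II.4.11]{Jantzen}). This morphism is injective on $U(k)$, since $G/C$
has no non-trivial character. So it restricts to an equivariant open immersion
on $U$. This gives the second assertion. \qed

\begin{remark}\label{rem:finite}
For fixed $n$, the scheme $M = \bfHom_{\gp}(G,\GL_n)$ has a finiteness property
in the spirit of Theorem \ref{thm:fact}: its connected components fall into
finitely many isomorphism classes. To see this, choose tori
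$T_1,\ldots,T_m \subset G$ whose product is dense, as in \cite{Cotner}. We may
assume that they are defined and split over a finite field $\bF_q$. On a
component of $M$, the weights of each $T_i$ are constant. Pulling back to
$T_1 \times \cdots \times T_m$, we see that the entries of the universal
representation lie in a subspace of $\cO(G)$ which is defined over $\bF_q$ and
has dimension at most $n^m$. So each component of $M$ is a component of a
subscheme of an affine space of dimension $n^{m+2}$, cut out by equations of
degree at most $2$ over $\bF_q$. There are only finitely many such subschemes.
\end{remark}

\end{document}
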